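\documentclass{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BF{\mathbb F}
\def\wh{\widehat}
\def\ti{\widetilde}
\def\ga{\gamma}
\def\a{\alpha}
\def\b{\beta}
\def\e{\epsilon}
\def\pt{\partial}
\def\sm{\smallsetminus}
\def\lk{\mathrm{lk}}
\def\ind{\mathrm{ind}}
\def\Aut{\mathrm{Aut}}
\def\Out{\mathrm{Out}}
\def\Zrat{Z^{\mathrm{rat}}}

\begin{document}

\title{On fibered knots with the same finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that hyperbolic fibered knots are classified, orientation included, by the finite type invariants of the loop filtration with values in $\BZ/p$, for any one prime $p$. The reason is that a pseudo-Anosov monodromy is determined by its action on the pro-$p$ completion of the fiber group.

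It follows that every topological concordance between two different such knots has a resonance in its Alexander modules.
\end{abstract}

\maketitle

\section{A question about fibered knots}

In \cite{GT}, Garoufalidis and Teichner answered a question about Seifert surfaces by means of the 2-loop term of the Kontsevich integral. Their paper was a test of how much $3$-dimensional topology such invariants contain. The argument rests on the following property, which was isolated in \cite{GR}.

\begin{definition}
Let $K$ be an oriented knot in an integral homology sphere. A Y-clasper in its complement is {\em null} if its leaves have linking number zero with $K$. An invariant $v$ with values in an abelian group has {\em finite null-type} if there is an $m$ such that
$$\sum_{\e\in\{0,1\}^m}(-1)^{|\e|}\,v(K_\e)=0$$
for every $K$ and any $m$ disjoint null Y-claspers. Here $K_\e$ is the result of surgery on the claspers with $\e_i=1$.
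\end{definition}

These invariants make up the {\em loop filtration}. The Alexander polynomial is one of them, and so is every term of the rational lift $\Zrat$ of the Kontsevich integral \cite{GK}. The best one could hope for is that they determine the knot. For Vassiliev invariants the corresponding statement is known for braids \cite{BN}, and is a well-known conjecture for knots. We prove it for the loop filtration on hyperbolic fibered knots.

\begin{theorem}\label{thm.main}
Fix a prime $p$. Two oriented hyperbolic fibered knots in $S^3$ are isotopic if and only if they have the same $\BZ/p$-valued invariants of finite null-type.
\end{theorem}

There is no condition on the genus or on the Alexander polynomial. The invariants thus distinguish nonisotopic mutants within this class, and they distinguish $8_{17}$ from its reverse.

\begin{remark}
Our invariants are torsion valued. We do not prove that $\Zrat$ alone, or the Vassiliev invariants, suffice. Both knots are assumed to be hyperbolic and fibered. The particular invariants that we use cannot see a connected summand with trivial Alexander polynomial.
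\end{remark}

The proof also has a consequence in dimension four. Let $W$ be the exterior of a locally flat concordance from $K$ to $K'$, and let $X$ be the exterior of $K$. Then $H_*(W,X;\BQ[t^{\pm1}])$ is finite dimensional over $\BQ$. Call the concordance {\em resonant} if some eigenvalue of $t$ on this space has a nonzero power in the multiplicative group generated by the roots of $\Delta_K\Delta_{K'}$. By Freedman's theorem \cite[11.7B]{FQ}, any two knots with trivial Alexander polynomial are joined by a nonresonant concordance. Fibered knots behave in the opposite way.

\begin{theorem}\label{thm.conc}
Hyperbolic fibered knots which are joined by a nonresonant topological concordance are isotopic.
\end{theorem}

\begin{corollary}\label{cor.ds}
Let $K,K'$ be hyperbolic fibered knots with irreducible Alexander polynomials. Suppose that $K\#-K'$ bounds a locally flat disk in $D^4$, and that the rational Alexander module of the knot maps onto that of the disk. Then $K$ and $K'$ are isotopic. In particular, this holds if $K\#-K'$ is topologically doubly slice.
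\end{corollary}

Miyazaki \cite{Mi}, building on \cite{CG}, obtained this conclusion for homotopy ribbon disks, where the whole knot group is assumed to map onto the group of the disk. The slice-ribbon conjecture predicts it for every smooth slice disk. We prove Theorem~\ref{thm.conc} and its corollary in an appendix.

\section{A relevant finite type invariant}

Let $K$ be an oriented knot in a homology sphere, with group $G$, meridian $t$ and longitude $\zeta$. Throughout, a hat denotes pro-$p$ completion. The completion $\wh F$ of $[G,G]$ is a free pro-$p$ group of finite rank, see Section~\ref{sec.null}. It carries the automorphism $f_*(x)=t^{-1}xt$ and the element $\zeta$. If $K$ is fibered, then $[G,G]$ is the group of the fiber and $f_*$ is the monodromy.

Let $I$ be the augmentation ideal of $\BF_p[[\wh F]]$. The image of $\wh F$ in $\BF_p[[\wh F]]/I^{k+1}$ is a finite $p$-group. We write $Q_k(K)$ for this group together with the induced automorphism and element. Given a knot $K_0$, put $v_{k,K_0}(K)=1\in\BZ/p$ if $Q_k(K)\cong Q_k(K_0)$, and $v_{k,K_0}(K)=0$ otherwise.

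\begin{proposition}[Finiteness]\label{prop.finite}
The invariants $v_{k,K_0}$ have finite null-type.
\end{proposition}

\begin{theorem}[Rigidity]\label{thm.rigid}
Let $\Sigma,\Sigma'$ be compact oriented surfaces with connected boundary, with groups $F,F'$ and boundary loops $\zeta,\zeta'$. Let $f_*,f'_*$ be induced by homeomorphisms which fix the boundary pointwise and which represent pseudo-Anosov maps $f,f'$ of the interiors. Suppose that there is an isomorphism $g:\wh F\to\wh F'$ with
$$g(\zeta)=\zeta'\quad\text{and}\quad gf_*=f'_*g.$$
Then $f$ and $f'$ are conjugate by an orientation preserving homeomorphism.
\end{theorem}

These two statements imply Theorem~\ref{thm.main}. If $K$ and $K'$ have the same invariants, then for every $k$ there is a finite nonempty set of isomorphisms $Q_k(K)\to Q_k(K')$. An element of their inverse limit is a map $g$ as above. The monodromies are pseudo-Anosov by Thurston's theorem. So Theorem~\ref{thm.rigid} gives a homeomorphism of knot complements which preserves the orientations of space and of the fiber. It extends to $S^3$ by \cite{GL}.

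The proof of Theorem~\ref{thm.rigid} has three parts.
\begin{itemize}
\item {\em Reconstruction.} A pseudo-Anosov map can be recovered from the linking numbers of its periodic orbits (Proposition~\ref{prop.rec}).
\item {\em Separation.} Unipotent representations of $F$ distinguish periodic points up to symmetry (Proposition~\ref{prop.sep}). Hence $g$ matches the periodic points of $f$ with those of $f'$.
\item {\em Invariance.} This matching preserves linking numbers, although these are not homotopy invariants (Proposition~\ref{prop.inv}).
\end{itemize}

The closest earlier work is that of Liu \cite{Li}, who matched periodic orbits through twisted Lefschetz numbers and showed that the action on {\em all} finite quotients determines a mapping class up to finitely many possibilities. See Xu \cite{Xu} for profinite rigidity among hyperbolic $3$-manifolds. With all finite quotients one can use the separability properties of $3$-manifold groups. Proposition~\ref{prop.finite} only provides $p$-quotients of the fiber group, and the second step replaces those properties.

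Several ideas are borrowed. Surfaces spanned by recombined orbits go back to Fried \cite{Fr}, and are related to linking numbers in \cite{Ma}. Lemma~\ref{lem.bool} is modeled on \cite{FKN}. The counting argument of the second step follows Lov\'asz's treatment of twin-free weighted graphs \cite{Lo}. The third step uses Turaev's intersection operations \cite{Tu} and a uniqueness property in the style of \cite{MT}. Its aim is analogous to cuspidalization in anabelian geometry \cite{Mo}.

\tableofcontents

\section{Null surgery modulo $p$}\label{sec.null}

A knot exterior $X$ is a homology circle with the homotopy type of a $2$-complex. So $t-1$ acts invertibly on $H_1$ and $H_2$ of the infinite cyclic cover with $\BF_p$ coefficients. The first group therefore has finite dimension $d$. The second is free over $\BF_p[t^{\pm1}]$, and therefore zero. By Stallings' theorem \cite{St}, any elements $x_1,\dots,x_d\in[G,G]$ that give a basis of this $H_1$ freely generate $\wh F$.

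\begin{proof}[Proof of Proposition~\ref{prop.finite}]
Surgery on a Y-clasper removes a handlebody and reglues it by a map that is trivial on the homology of the boundary. Remove the handlebodies of $m$ null claspers from $X$, and let $N$ be the kernel of the linking number with $K$ in the group of the remaining manifold. It contains the groups of the boundaries of the handlebodies, and it maps onto the commutator subgroup of each $K_\e$. If $a$ is a conjugate of a meridian of the $i$th handlebody, then there is a $c\in[N,N]$ such that
\begin{equation}\label{eq.ac}
a=c^{\e_i}\quad\text{in the group of } K_\e.
\end{equation}
These are the defining relations. So we can choose the same $x_1,\dots,x_d\in N$ for all $\e$, and the $x_j$ together with the elements $a$ span $H_1(N;\BF_p)$.

Let $\mathcal A=\BF_p\langle X_1,\dots,X_d\rangle/(\deg>k)$, and let $\rho_\e:N\to\mathcal A^\times$ be the Magnus expansion of $K_\e$, with $x_j\mapsto1+X_j$. The image of $\rho=(\rho_\e)_\e$ is a finite $p$-group, so it is generated by the $\rho(x_j)$ and the $\rho(a)$.

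We claim that for $y\in N$ and $j\ge1$, the coefficients of degree $j$ of $\rho_\e(y)$ are polynomials in $\e$ of degree at most $j-1$. Assume this in degrees below $j$. The identity $[u,v]-1=(uv-vu)u^{-1}v^{-1}$ shows that, for $c\in[N,N]$ and $1\le l\le j$, the coefficients of degree $l$ of $\rho_\e(c)$ have degree at most $l-2$ in $\e$. By \eqref{eq.ac} we have $\rho_\e(a)=1+\e_i(\rho_\e(c)-1)$. So the claim holds up to degree $j$ for the generators, and it is preserved by products.

Now $Q_k(K_\e)$ is determined by the coefficients of $\rho_\e(\zeta)$ and of the $\rho_\e(t^{-1}x_jt)$. Their number $s$ depends only on $d$ and $k$, and every function $\BF_p^s\to\BF_p$ is a polynomial of degree at most $sp$. Thus $v_{k,K_0}(K_\e)$ has degree at most $spk$ in $\e$. It vanishes unless $d$ is the rank belonging to $K_0$. The alternating sum is therefore zero once $m$ exceeds a bound depending only on $p$, $k$ and $K_0$.
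\end{proof}

\section{Linking numbers of periodic orbits}

\subsection{A brief review of pseudo-Anosov maps}

Let $S$ be a closed oriented surface and $Z\subset S$ a nonempty finite set. Let $f$ be a pseudo-Anosov map of $(S,Z)$ which fixes $Z$ pointwise. One-pronged points are allowed in $Z$. We call the cone points and the points of $Z$ {\em singular}, and all other points {\em regular}. A leaf is regular if it does not end at a singular point. The regular set has oriented flat charts $(u,s)$, of total area one, in which $f$ has derivative $\pm\mathrm{diag}(\lambda,\lambda^{-1})$.

We use the following standard facts \cite{FLP}. No leaf joins two singular points, half-infinite leaves are dense, and both foliations are ergodic. If there are no one-pronged points then $f$ is expansive. There is a Markov partition with sides on singular leaves and with primitive transition matrix. Every point has boundedly many codes, and a point on two regular leaves has just one.

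Let $X_n$ be the fixed set of $f^n$. Up to a bounded number of exceptions, $X_n$ is the set $\Omega_n$ of admissible sequences indexed by $\BZ/n$. We give these sets the uniform probability, which converges to area. By the Perron--Frobenius theorem, blocks of coordinates separated by gaps of length $L$ are independent up to a factor that tends to $1$ as $L\to\infty$. This holds uniformly in $n$, and also after conditioning on coordinates outside the gaps. We refer to it as {\em mixing}.

A point $x\in X_n$ gives a closed curve $\ga_x$ in the closed mapping torus $M_n$ of $f^n$. A {\em cycle} $\a=\sum a_xx\in\BQ[X_n]$ is {\em null} if $\sum a_x\ga_x$ bounds a rational $2$-chain. Intersecting such a chain with $\ga_y$, for $y$ outside the support of $\a$, defines a {\em linking function} $W(y)$ of $\a$. If $\b$ is a null cycle disjoint from $\a$, then $W(\b)=\lk(\a,\b)=\lk(\b,\a)$.

\begin{definition}
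Let $f'$ be a second such map, on $(S',Z')$. A {\em linking correspondence} of period $n$ is a bijection $\Phi:Y\to Y'$, where $Z\subset Y\subset X_n$ and $Y'\subset X'_n$, with the following properties. It maps $Z$ onto $Z'$. A cycle $\a$ is null if and only if $\Phi\a$ is null. If $\a,\b$ are disjoint null cycles and $\b$ avoids $Z$, then $\lk(\Phi\a,\Phi\b)=\lk(\a,\b)$.
\end{definition}

\subsection{Closing polygons}

Let $A^+,A^-$ be $1$-chains in $S$ with $\pt A^-=\a=-\pt A^+$, and let $0<m<n$. Flow $A^+$ forward for time $m$ and $A^-$ backward for time $n-m$. The resulting strips show that $\a$ is homologous in $M_n$ to the difference of the cycles $A^++A^-$ and $f^mA^++f^{m-n}A^-$, lying at levels $0$ and $m$. If these bound $2$-chains $C_0$ and $C_1$ in $S$, which we regard as functions, then $\a$ has a linking function with
\begin{equation}\label{eq.W}
W(y)=C_0(y)-C_1(f^my)\quad\text{for $y$ not on } A^\pm .
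\end{equation}

We apply this in two ways. First suppose that $x,\ti x\in\Omega_n$ agree on the windows $[i-L,i+L]$ and $[j-L,j+L]$. Swap their parts on $[i,j]$ to get $z$ and $\ti z$, and call $x+\ti x-z-\ti z$ an {\em exchange cycle}. At time $i$, let $A^+$ consist of the straight segments between the points that agree on $[i,j]$, and $A^-$ of those between the points that agree on $[j,i+n]$. Then \eqref{eq.W} shows that an exchange cycle is null. It has a linking function that vanishes at $y$, unless a code of $y$ agrees with $x$ on one of the two windows.

Secondly, a {\em polygon} is a $1$-cycle $A=A^u+A^s$ made of segments of regular unstable and stable leaves. Fix $k$ so that any two symbols can be joined in $k$ steps. Let $\omega$ be an admissible word on $[n/4+k,\,3n/4-k]$, and let $Q_\omega$ be the set of points with a code that contains $\omega$ in this position. For a vertex $v$ of $A$, define $v_\omega\in\Omega_n$ to be the code of $v$ on $[-n/4,n/4]$, followed by $\omega$. Each of the two gaps is filled by a word that depends only on the adjacent symbols. Applying this to the vertices in $\pt A^u$ gives a cycle $\a_\omega$ supported in $Q_\omega$, which we call a {\em closing} of $A$.

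\begin{lemma}\label{lem.close}
For large $n$ and all $\omega$, the cycle $\a_\omega$ is homologous to $A$ in $M_n$. If $A=\pt C$, then $\a_\omega$ has a linking function which equals $C$ outside $Q_\omega$ and outside an $o(1)$-neighborhood of $A$.
\end{lemma}

\begin{proof}
Let $[v,v']$ be a stable side. Its iterates never meet the stable sides of the partition. The backward iterates of the unstable sides of the partition shrink to singular points. So there is an $L$ such that $f^i[v,v']$ lies inside one rectangle for each $i\ge L$. Hence $v_\omega$ and $v'_\omega$ agree from time $L$ to the end of $\omega$. Join them by the arc which is straight at time $L$. These arcs form a chain $A^+$ converging to $A^s$, and in the same way we get $A^-$ converging to $A^u$. For $m=\lfloor n/2\rfloor$, the cycle $f^mA^++f^{m-n}A^-$ lies in the rectangle $f^mQ_\omega$. Now apply \eqref{eq.W}.
\end{proof}

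The number of words $\omega$ tends to infinity, while each point lies in boundedly many $Q_\omega$. So we can make $Q_\omega$ miss any set of bounded size.

\begin{lemma}\label{lem.twin}
Fix $b$ and $\e>0$. For large $n$ and every $E\subset X_n$ with $|E|\le b$:
\begin{itemize}
\item[(i)] The regular points of $X_n\sm E$ span $H_1(M_n;\BQ)$.
\item[(ii)] If $x,y\in E$ are at distance at least $\e$, then some null cycle on the regular points of $X_n\sm E$ has a linking function with $W(x)\ne W(y)$.
\end{itemize}
If there are no one-pronged points, (ii) holds for all distinct $x,y\in E$.
\end{lemma}

\begin{proof}
Polygons span $H_1(S)$, and the image of $H_1(S)$ together with any one $\ga_x$ spans $H_1(M_n)$. This gives (i). For (ii), choose finitely many disks with polygonal boundary such that any two points at distance at least $\e$ lie well inside and well outside one of them. For the last statement, expansivity lets us first move $x$ and $y$ apart by a power of $f$.
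\end{proof}

\subsection{Locality}

A {\em random $L$-exchange} at times $i,j$ is obtained by choosing $x$ uniformly, and then $\ti x$ uniformly among the sequences that agree with $x$ on the two windows. Each of the four sequences is then uniformly distributed.

\begin{lemma}\label{lem.bool}
Let $b_n:\Omega_n\to\{0,1\}$ have means tending to $\vartheta\in(0,1)$. Suppose that for every $\e>0$ there is an $L$ such that, for large $n$ and all $i,j$,
$$b_n(x)+b_n(\ti x)=b_n(z)+b_n(\ti z)$$
holds with probability at least $1-\e$ for a random $L$-exchange. Then along a subsequence there are times $s_n$ with the following property. For every $\e>0$ there is an $L$ such that, for large $n$, $b_n$ agrees with probability at least $1-\e$ with a function of the coordinates in $[s_n-L,s_n+L]$.
\end{lemma}

\begin{proof}
For an arc $J\subset\BZ/n$, let $E_J$ average over the coordinates in $J$, and put $\iota(J)=\|b_n-E_Jb_n\|_2$. We claim that for every $\e>0$ there is an $L$ such that, for large $n$:
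\begin{itemize}
\item[(A)] $\iota(J_1\cup J_2)\le\iota(J_1)+\iota(J_2)+\e$ if $J_1\sm J_2$ and $J_2\sm J_1$ are at distance at least $L$.
\item[(B)] $\iota(J_1)\,\iota(J_2)\le\e^2$ if $J_1$ and $J_2$ are at distance at least $L$.
\end{itemize}
In the situation of (A), mixing shows that $E_{J_1}E_{J_2}b_n$ is uniformly close to $E_{J_1\cup J_2}b_n$, and (A) follows.

For (B), resample $x$ on $J_1$ and, independently, on $J_2$. Let $\delta_1,\delta_2$ be the resulting changes of $b_n$. The events $\delta_1=1$ and $\delta_2=-1$ have probabilities $\iota(J_1)^2$ and $\iota(J_2)^2$. They are disjoint, because they force different values of $b_n(x)$. Enlarge $J_l$ to $J_l^+$ by a long window at each end. By hypothesis, $\delta_l$ is very likely to be unchanged when we resample outside $J_l^+$. So it is very likely to equal a function of the old and new coordinates in $J_l^+$. By mixing, the two events are then nearly independent, which proves (B).

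If along a subsequence there are arcs of bounded length with $\iota$ bounded below, let $s_n$ be their centers. Then (B) proves the lemma. Otherwise $\iota$ tends to zero uniformly on arcs of any bounded length. Take $\e$ small, and let $s$ be minimal with $\iota([1,s])\ge\e$. The arcs
$$[1,s-1],\quad[s-3L,s+3L],\quad[s+L,n-L],\quad[-3L,3L]$$
all have $\iota\le\e$, the third one by (B). If $s>n-4L$, replace the last three by $[s-3L,n+3L]$. Now (A) gives $\iota(\BZ/n)\le7\e$, whereas $\iota(\BZ/n)^2\to\vartheta(1-\vartheta)$.
\end{proof}

\subsection{Reconstruction}

\begin{proposition}[Reconstruction]\label{prop.rec}
Suppose that for infinitely many $n$ there are linking correspondences $\Phi_n:Y_n\to Y'_n$, where $X_n\sm Y_n$ and $X'_n\sm Y'_n$ have bounded size. After passing to a subsequence and composing each $\Phi_n$ with a power of $f'$, there is a homeomorphism $h:S\to S'$ such that:
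\begin{itemize}
\item[(a)] The distance from $\Phi_nx$ to $hx$ tends to zero in probability.
\item[(b)] Outside a finite set, $h$ is affine and preserves the quadratic form $du\cdot ds$.
\item[(c)] If $y$ lies in $Y_n$ for all large $n$, and $y$ and $hy$ are regular, then $\Phi_ny\to hy$.
\item[(d)] Suppose moreover that each $n$ divides the next, that $hf^n=f'^{\pm n}h$, and that each regular point has only finitely many images under the $\Phi_n$. Then $\Phi_n=h$ on $Z$ for large $n$.
\end{itemize}
\end{proposition}

\begin{proof}
By a rectangle we mean a closed flat rectangle in the regular set, with sides on regular leaves. Write $\square=-\pt_u\pt_s$. If $A=\pt R$, then $\pt A^u=\square1_R$ is the alternating sum of the corners of $R$, and we denote it by $\square R$.

{\em Step 1: a measurable limit.} Fix a rectangle $R$, and put $b_n=1_R\circ\Phi_n^{-1}$. Let $\a$ be a closing of $\pt R$ supported in $Y_n\sm Z$, and let $\b$ be a random $L$-exchange cycle for $f'$. By Lemma~\ref{lem.close}, with probability tending to one,
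$$b_n(\b)=\lk(\a,\Phi_n^{-1}\b)=\lk(\Phi_n\a,\b).$$
This vanishes unless one of the four points of $\Phi_n\a$ matches $\b$ on a window, which is unlikely for large $L$. So Lemma~\ref{lem.bool} applies and gives times $s_n(R)$.

Do this, by a diagonal argument, for a countable family of rectangles that generates the Borel sets of the regular part. Take them so small that any two are disjoint from a third. Disjoint rectangles give functions with product zero. By mixing, their times stay at bounded distance. So one sequence $s_n$ serves for all $R$, and after composing with powers of $f'$ we have $s_n=0$.

Pass to a subsequence on which the law of $(x,\Phi_nx)$ converges to a measure $\kappa$ on $S\times S'$. Both marginals are area. With respect to $\kappa$, each $1_R(x)$ is a limit of functions of the second coordinate. So the first coordinate is almost surely a function of the second. Now apply the same argument to $\Phi_n^{-1}$. The resulting times are bounded, since otherwise mixing would make $\kappa$ a product measure. Hence $\kappa$ is the graph of an invertible area preserving measurable map $h$.

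{\em Step 2: a differential equation.} Choose rectangles $R\subset S$ and $R'\subset S'$ independently, with bounded densities in compact parts of their four-parameter families. Close them with uniformly random words, to get cycles $\a$ and $\a'$. Each point of $\a$ has bounded density with respect to the uniform measure. So every limit law of this point and its image is dominated by a multiple of $\kappa$. It follows that $\Phi_n\a\to h\,\square R$ in probability, and likewise $\Phi_n^{-1}\a'\to h^{-1}\square R'$. By Lemma~\ref{lem.close}, the identity $\lk(\a,\Phi_n^{-1}\a')=\lk(\Phi_n\a,\a')$ becomes in the limit
$$1_R(h^{-1}\square R')=1_{R'}(h\,\square R)\quad\text{for almost all } R,R'.$$
Thus for almost every $R$, the function $B_R=1_R\circ h^{-1}$ satisfies
\begin{equation}\label{eq.box}
\square B_R=h\,\square R
\end{equation}
as a distribution on the regular set of $S'$.

For almost every $R$, the four points of $h\,\square R$ lie on regular leaves. Let $T$ consist of these points and the singular points. Outside $T$, we have locally $B_R=a(u)+b(s)$. Since $B_R$ takes only the values $0$ and $1$, one of the two summands is constant. So the supports of $\pt_uB_R$ and $\pt_sB_R$ are disjoint closed subsets of $S'\sm T$, and they are unions of stable, respectively unstable, leaves of $S'\sm T$.

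If one of them contained a half-infinite leaf, it would be everything and the other would be empty. By ergodicity $B_R$ would then be constant, which it is not. So both consist of segments between points of $T$, and these segments cannot end at singular points. Hence $B_R$ is locally constant outside a finite union $J_R$ of leaf segments with endpoints in $h\,\square R$.

{\em Step 3: continuity.} A smooth product function $\psi=a(u)b(s)$ with small support in the regular set is an integral of the functions $1_R$ against a bounded density. Hence $\psi\circ h^{-1}$ is the corresponding integral of the $B_R$. A given point of $S'$ lies on $J_R$ only for a null set of $R$. So $\psi\circ h^{-1}$ is continuous on all of $S'$, by dominated convergence. It follows that $h^{-1}$ agrees almost everywhere with a continuous map $h'$ from $S'$ to the one-point compactification of the regular set of $S$. In the same way, we may take $h$ to be a continuous map from $S$ to the one-point compactification of the regular set of $S'$.

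Let $U\subset S$ and $U'\subset S'$ be the sets of regular points with regular image. Then $h$ and $h'$ are inverse homeomorphisms between $U$ and $U'$. Suppose that a regular point $x$ is not the image under $h'$ of a singular point. Then almost all points near $x$ are mapped outside a fixed neighborhood of the singular set, so $x\in U$. Thus $U$, and similarly $U'$, has finite complement. Adding the ends extends $h$ to a homeomorphism $S\to S'$. This proves (a).

For almost every small $R\subset U$, the curve $h(\pt R)$ equals $J_R$. So $hR$ is a rectangle, and its corners are the images of those of $R$. Hence $h$ has locally the form $(a(u),b(s))$ or $(b(s),a(u))$. Since $h$ preserves area, $a$ and $b$ are affine with $|a'b'|=1$. The signs in \eqref{eq.box} give $a'b'=1$. This proves (b).

{\em Step 4: individual points.} For (c), suppose that $\Phi_ny\to y'$ along a subsequence. Take a small rectangle $R$ with a corner at $y$. Close it using the code of $y$ for $\omega$ and for the gaps, so that $y_\omega=y$. Since $X_n\sm Y_n$ is bounded, we can choose $R$ so that the other three points lie in $Y_n$ infinitely often. We may assume that their images converge. Step 2, with this fixed $R$, shows that $\square1_{hR}$ is a signed sum of four point masses, one of which is at $y'$. So $y'$ is a corner of $hR$. Shrinking $R$ gives $y'=hy$.

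For (d), suppose that $z\in Z$ and $\Phi_nz=hq$ with $q\ne z$, along a subsequence. By (c) and a diagonal argument, we may assume that all points $y\in\bigcup X_n$ outside a finite set $E\ni z,q$ satisfy $\Phi_ny=hy$ for large $n$. Lemma~\ref{lem.twin} gives a period $n_0$ and disjoint cycles $\sigma,\a$ on regular points of $X_{n_0}\sm E$, such that $z-\sigma$ and $\a$ are null and $\a$ has a linking function with $W(z)\ne W(q)$. These properties lift to the covers $M_n$ of $M_{n_0}$.

By (b), $h$ induces an orientation preserving homeomorphism $M_n\to M'_n$, which either preserves or reverses all orbits. For large $n$ we have $\Phi_n\a=h\a$ and $\Phi_n(z-\sigma)=h(q-\sigma)$. So $q-\sigma$ is null and $\lk(z-\sigma,\a)=\lk(q-\sigma,\a)$. This contradicts $W(z)\ne W(q)$.
\end{proof}

\section{The Reidemeister trace}

\subsection{A review of the trace formula}

Let $F=\pi_1(S\sm Z)$, with basis $x_i$. The mapping torus $M^\circ$ of $f$ on $S\sm Z$ has the group $\langle F,t\mid t^{-1}xt=f_*(x)\rangle$. The {\em Reidemeister trace} is
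$$\mathcal R(f)=t-\sum_i t\,\frac{\pt f_*(x_i)}{\pt x_i}\ \in\BZ[tF].$$
We consider its terms up to conjugation by $F$. It is a twisted trace, so it does not depend on the basis, and the same holds for bases of $\wh F$. For any homeomorphism of a compact surface with boundary, it is the sum of the orbits of the fixed point classes, weighted by their indices \cite{FH}. Blowing up $Z$ to circles, we get
\begin{equation}\label{eq.trace}
\mathcal R(f)=\sum_{x\in X_1\sm Z}\ind(x)\,\ga_x+\text{peripheral terms},
\end{equation}
with at most one peripheral term for each point of $Z$. All $\ind(x)$ are nonzero, and they are $\pm1$ at regular points.

A $\BQ_p$-valued function on a finitely generated group, or on a coset of it, is {\em polynomial} if its linear extension kills a power of the augmentation ideal. These functions are the matrix coefficients of unipotent representations, so they form an algebra. A {\em class function} on $tF$ is a function that is invariant under conjugation by $F$.

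\begin{definition}
Two elements of $tF$ are {\em trace equivalent} if all polynomial class functions agree on them. A trace class is {\em essential} if its total coefficient in $\mathcal R(f)$ is nonzero.
\end{definition}

Polynomial class functions can take any prescribed values on finitely many trace classes. They extend continuously to $t\wh F$, and so does the definition. If $\ga$ and $\delta$ are trace equivalent, then so are $\ga^n$ and $\delta^n$ for the map $f^n$.

Let $\Aut(S,Z)$ be the group of affine homeomorphisms that preserve $Z$ and $du\cdot ds$. The derivative has finite kernel and discrete image \cite{Ve}, so $\langle f\rangle$ has finite index in this group.

\subsection{Separation}

\begin{proposition}[Separation]\label{prop.sep}
Suppose that each point of $Z$ has more prongs than any point outside $Z$. Let $x$ be a regular fixed point of $f$. Then $\ga_x$ is not trace equivalent to a peripheral element. If it is trace equivalent to $\ga_y$, where $y\in X_1\sm Z$, then $y=hx$ for some $h\in\Aut(S,Z)$ that fixes $Z$ pointwise.
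\end{proposition}

\begin{proof}
Let $\delta$ be the peripheral element or the class $\ga_y$ in question, and fix a large $n$. We will remove the orbits of $f^n$ one at a time.

Let $P_r$ be the pure braid group of $S\sm Z$ on $r$ strands. Let $B_r$ be the coset of $P_r$ of degree one in the group of the mapping torus of $f^n$ acting on the configuration space. Conjugacy classes in $B_r$ are closed pure braids in $M_n$ that avoid the orbits of $Z$. We count these orbits as extra strands.

The complement of a braid $b\in B_r$ is again a mapping torus. Its Reidemeister trace $\mathcal R(b)$ lies in $\BZ[B_{r+1}]$. For a class function $\theta$ on $B_{r+1}$, define a class function on $B_r$ by
$$T\theta(b)=\theta(\mathcal R(b)).$$
If $\theta$ is polynomial, then so is $T\theta$. Indeed, $P_{r+1}=N\rtimes P_r$, where $N$ is the group of the surface with $r$ more punctures. The group $P_r$ acts unipotently on $H_1(N)$, and hence on $\BQ[N]$ modulo any power of the augmentation ideal. So the truncated Fox derivatives in $\mathcal R(b)$ are polynomial in $b$. Therefore
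\begin{equation}\label{eq.T}
T^{r-1}\theta(\ga_x^n)=T^{r-1}\theta(\delta^n)
\end{equation}
for every polynomial class function $\theta$ on $B_r$.

{\em The braids that occur.} Call a braid {\em tame} if its strands lie in thin solid tori around the curves $\ga_a$, $a\in X_n$, and if in each solid torus they form a product of Dehn twists along disjoint curves in a disk. The braids $\ga_x^n$ and $\delta^n$ are tame.

To represent a tame braid $b$, change $f^n$ near each occupied point $a$ so that it is the identity on a smaller disk, and compose with the twists in that disk. An unoccupied point $a$ contributes $\ind(a)\,(b\cup\ga_a)$ to $\mathcal R(b)$. Every other fixed point is near an occupied point. It lies where the map is the identity, or in a twisting annulus, or in the annulus around the smaller disk. In each case, adding its orbit gives a tame braid.

So both sides of \eqref{eq.T} are finite sums over tame braids. Take $r=|X_n\sm Z|$. The braids with only one strand in each solid torus are then the orderings of $X_n\sm Z$. On the left side, each ordering that begins with $x$ has the same nonzero coefficient $\prod_{a\in X_n\sm Z,\,a\ne x}\ind(a)$. Every other tame braid has two {\em parallel} strands, which cobound an annulus missing the remaining strands. They are found inside an innermost twisting curve, or disk, that encloses more than one strand.

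{\em Linking numbers are polynomial.} The class of the $i$th strand $\ga_i$ in $H_1(M_n;\BQ)$ is an affine class function on $B_r$. Represent the elements of $P_r$ in a thin slab. Choose two disjoint systems of curves $e_l$ and $e'_l$ that represent a basis of $H_1(M_n;\BQ)$ and miss all strands. One can take a curve parallel to an orbit of $Z$, and curves in fibers outside the slab. Writing $[\ga_i]=\sum c_{il}[e_l]$, put
$$L_{ij}=\lk\Big(\ga_i-\sum c_{il}e_l,\ \ga_j-\sum c_{jl}e'_l\Big),\qquad i\ne j.$$
On products $w_1^{\e_1}w_2^{\e_2}w_3^{\e_3}w_0$ in $P_r$, both cycles are affine in $\e\in\{0,1\}^3$, and by general position they are carried by fixed disjoint graphs. So $L_{ij}$ is quadratic in $\e$, and hence polynomial on $B_r$.

For a set $I$ of $b_1(M_n)+1$ strands, Cramer's rule gives a null cycle $\a_I$ on $I$ whose coefficients are minors of $(c_{il})$. If $I$ and $J$ are disjoint, then $\lk(\a_I,\a_J)$ is a polynomial in the $c_{il}$ and $L_{ij}$. So it is a polynomial class function.

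Let $b_0$ be an ordering that begins with $x$, and let $b$ be a tame braid which is trace equivalent to $b_0$. Then corresponding strands are homologous. Every null cycle on $b_0$ is a sum of null cycles with minimal supports inside its own. By Lemma~\ref{lem.twin}(i), any two disjoint minimal ones are multiples of $\a_I$ and $\a_J$ for some disjoint $I,J$. Hence corresponding null cycles on $b_0$ and $b$ have the same linking numbers. By Lemma~\ref{lem.twin}(ii), $b$ has no parallel strands. So $b$ is an ordering too.

{\em Conclusion.} Choose $\theta$ so that, on the finitely many braids in \eqref{eq.T}, it is the indicator function of the trace class of $b_0$. By the above, the left side is nonzero. So some braid on the right side is trace equivalent to $b_0$, and is therefore an ordering. In particular, $\delta$ is not peripheral.

Comparing the two orderings gives a linking correspondence $\Phi_n:X_n\to X_n$ that fixes $Z$ pointwise and sends $x$ to $y$. It preserves the trace class of each point for $f^n$, because class functions of one strand pull back to $B_r$.

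Let $n$ run through the factorials. Proposition~\ref{prop.rec} gives a map $h$. It preserves cone angles, so it lies in $\Aut(S,Z)$, and $y=hx$ by (c). Apply what we have just proved to each $f^n$. It shows that $\Phi_n$ moves every regular periodic point within its finite $\Aut(S,Z)$-orbit. Also $hf^n=f^{\pm n}h$ for large $n$. So (d) applies, and $h$ fixes $Z$ pointwise.
\end{proof}

\subsection{Derivations}

Let $\mathcal U$ be the completion of $\BQ_p[F]$ at the augmentation ideal. Let $D$ be a derivation of $\mathcal U$ which preserves this ideal and commutes with $f_*$, and put $Dt=0$. If $\theta$ is a polynomial class function on $tF$, then so is $\ga\mapsto\theta(D\ga)$.

\begin{lemma}\label{lem.der}
If $\ga\in tF$ lies in an essential trace class and $\theta(\ga)=0$, then $\theta(D\ga)=0$.
\end{lemma}

\begin{proof}
First suppose that $\theta$ vanishes on all essential classes. The completed bimodule of noncommutative $1$-forms of $\mathcal U$ is free on the $dx_i$, and $f_*$ acts on it. Its twisted trace is the sum of $ta\otimes bt^{-1}$ over the terms $a\,dx_i\,b$ of the $d(f_*x_i)$, taken modulo commutators in each factor. It does not depend on the basis. If $f_*x_i=ax_ib$, then $bt^{-1}$ is conjugate to $(ta)^{-1}$, and the same holds for the terms coming from inverse letters. So if $\mathcal R(f)=\sum n_\delta\,\delta$, this trace equals $t\otimes t^{-1}-\sum n_\delta\,\delta\otimes\delta^{-1}$.

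Over $\BQ_p[\e]/\e^2$, the automorphism $1+\e D$ commutes with $f_*$. Computing the trace in the basis $d(x_i+\e Dx_i)$ shows that it is fixed by this automorphism. Hence
$$\sum n_\delta\big(\theta(D\delta)\,\theta'(\delta^{-1})+\theta(\delta)\,\theta'(D(\delta^{-1}))\big)=0$$
for every polynomial class function $\theta'$ on $Ft^{-1}$. All four factors are constant on trace classes, so the second terms sum to zero. Since $\theta'$ is arbitrary, $\theta(D\delta)=0$ on every essential class.

For the general case we use the Poincar\'e--Birkhoff--Witt decomposition $\mathcal U=\prod_k\mathcal U_k$, where $\mathcal U_k$ is the closed span of the $k$th powers of Lie elements. It is invariant under $f_*$ and under conjugation by $F$. Decomposing the cocycle $w\mapsto w^{-1}Dw$ accordingly gives $D=\sum D_k$, where each $D_k$ is a derivation of the same kind.

Choose a polynomial class function $\chi$ with $\chi(\ga)=0$ and with value $1$ on the other essential classes. The first case applies to $\theta-\theta\chi^{k+1}$, and gives $\theta(D_k\ga)=(\theta\chi^{k+1})(D_k\ga)$. Now $D_k\ga\in\ga\,\mathcal U_k$, and for a Lie element $\xi$ we have
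$$(\theta\chi^{k+1})(\ga\xi^k)=\frac{d^k}{d\tau^k}\Big|_{\tau=0}\theta(\ga e^{\tau\xi})\,\chi(\ga e^{\tau\xi})^{k+1}=0 .$$
So $\theta(D_k\ga)=0$ for all $k$.
\end{proof}

\subsection{Invariance}

Let $\Sigma$ be the compact surface with interior $S\sm Z$. Let $\zeta_0,\zeta_1,\dots$ be its oriented boundary loops, with the base point on $\zeta_0$. Assume that $f_*$ is induced by a homeomorphism that is the identity near $\pt\Sigma$, and similarly for $f'_*$. Let $g:\wh F\to\wh F'$ be an isomorphism such that $gf_*=f'_*g$, $g(\zeta_0)=\zeta'_0$, and $g(\zeta_i)$ is conjugate to $\zeta'_i$ for all $i$. We extend it by $g(t)=t$. It then induces a bijection of trace classes.

The {\em residue} of a cohomology class at a removed orbit is its value on a small positive loop in the fiber around that orbit.

\begin{proposition}[Invariance]\label{prop.inv}
Let $y_1,\dots,y_k$ be distinct regular fixed points of $f$ in essential trace classes. Let $y'_1,\dots,y'_k$ be distinct regular fixed points of $f'$ such that $g(\ga_{y_j})$ is conjugate to $\ga_{y'_j}$ under $\wh F'$. For every $c'\in H^1(M'^\circ\sm\bigcup\ga_{y'_j};\BZ)$ there is a class $c\in H^1(M^\circ\sm\bigcup\ga_{y_j};\BZ_p)$ with the same residues, such that
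$$\sum_{\ga_y\in\mathcal C}\ind(y)\,c(\ga_y)=\sum_{\ga_{y'}\in g\mathcal C}\ind(y')\,c'(\ga_{y'}).$$
Here the sums are over fixed points, and $\mathcal C$ is any trace class containing no $\ga_{y_j}$ such that neither $\mathcal C$ nor $g\mathcal C$ contains a peripheral element.
\end{proposition}

\begin{proof}
{\em One point.} Remove a point from a collar of $\zeta_0$. The group becomes $F*\langle z\rangle$, with boundary loop $\zeta_0z$. Pushing the point around loops gives automorphisms $P_w$, $w\in F$, which fix $\zeta_0z$ and induce the identity on $F$. We index them so that $P_w(z)=\ell_wz\ell_w^{-1}$, where $\ell_w$ maps to $w\in F$ and has exponent sum zero in $z$. Then $P_vP_w=P_{wv}$. Write $\pt_z$ for the Fox derivative followed by $z\mapsto1$, and put
$$\eta(w,x)=\pt_zP_w(x),\qquad\mu(w)=\pt_z\ell_w\qquad(w,x\in F).$$
These are versions of Turaev's intersection and self-intersection maps. Both commute with $f_*$. The chain rule gives
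\begin{equation}\label{eq.mu}
\mu(wv)=\mu(w)v+w\mu(v)+\eta(v,w)-\mathrm{aug}(\eta(v,w))\,wv .
\end{equation}
The $P_w$ act unipotently on homology, so they lie in a pro-$p$ group of automorphisms of the completion. Hence $\eta$ and $\mu$ extend continuously to $\wh F$, with values in $\Lambda=\BZ_p[[\wh F]]$.

For fixed $w$, the map $\eta(w,\cdot)$ is a crossed homomorphism. It satisfies $\eta(w,\zeta_0)=\zeta_0(1-w)$, because $P_w$ fixes $\zeta_0z$. It satisfies $\eta(w,\zeta_i)\in(1-\zeta_i)\Lambda$ for $i\ne0$, because $P_w$ conjugates $\zeta_i$ by an element that dies in $F$. This second condition is unchanged when $\zeta_i$ is replaced by a conjugate.

These properties determine $\eta(w,\cdot)$. Indeed, the difference of two solutions has a cohomology class that comes from $H^1(\Sigma,\pt\Sigma;\Lambda)\cong H_1(\Sigma;\Lambda)$. This group vanishes, since the $x_i-1$ are a basis of the augmentation ideal of $\Lambda$. So the difference is $x\mapsto(x-1)r$ with $(\zeta_0-1)r=0$, and $r=0$ because $\Lambda$ is a domain.

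It follows that $g$ carries $\eta$ to $\eta'$. It need not carry $\mu$ to $\mu'$. However, \eqref{eq.mu} shows that
$$D(w)=g^{-1}\mu'(gw)-\mu(w)$$
extends to a derivation of $\mathcal U$. It commutes with $f_*$ and has values in the augmentation ideal.

{\em Several points.} Let $E=F*\langle z_1,\dots,z_k\rangle$, and let $N$ be the kernel of $\wh E\to\wh F$. Drag the points $y_j$ into the collar. The map $f$, punctured at these points, then induces an automorphism $\psi$ of $E$, which is $f_*$ followed by a pure braid. We have $\psi(z_j)=\ell_jz_j\ell_j^{-1}$, where $\ell_j$ has exponent sum zero in $z_j$. If $w_j\in F$ is the image of $\ell_j$, then $tw_j$ represents $\ga_{y_j}$. Forgetting all points but one shows that
\begin{equation}\label{eq.psi}
\pt_{z_j}\psi(x)=\eta(w_j,f_*x)\quad(x\in F),\qquad\pt_{z_j}\ell_j=\mu(w_j).
\end{equation}

Define $\psi'$ in the same way. Conjugating $\psi'$ by pure braids conjugates the $tw'_j$ by arbitrary elements of $F'$, so we can make $w'_j$ converge to $g(w_j)$. By compactness, we may assume that the automorphisms converge on $\wh E'$, and that the transported classes $c'$ converge $p$-adically. Pull the limits back by $g$, extended by $z_j\mapsto z_j$. We obtain an automorphism $\psi''$ of $\wh E$ and a homomorphism $c:\wh E\rtimes_{\psi''}\BZ\to\BZ_p$ with the residues of $c'$.

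The automorphism $\psi''$ induces $f_*$ on $\wh F$, and satisfies \eqref{eq.psi} with $\mu+D$ in place of $\mu$. The module $N/[N,N]$ is free over $\Lambda$ on the $z_j$, with coordinates $\pt_{z_j}$. So $\psi$ and $\psi''$ agree modulo $[N,N]$. In particular $c$ is also invariant under $\psi$, and is a cohomology class of the required kind.

Let $\theta$ be a polynomial class function with $\theta(tw_j)=0$ for all $j$. Evaluate the continuous class function $c\theta$ on the Reidemeister traces of $\psi$ and $\psi''$, in the basis $x_i,z_j$. Let $\mathfrak n$ be the kernel of $\BZ_p[[\wh E]]\to\Lambda$. Since $c$ is a homomorphism, $c\theta$ kills $t\mathfrak n^2$.

The $x_i$-derivatives of elements of $N$ lie in $\mathfrak n$. So for $m\in[N,N]$, both $m-1$ and $\pt m/\pt x_i$ lie in $\mathfrak n^2$. Therefore the $x_i$-terms of the two traces have the same value. The $z_j$-term for $\psi$ is
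$$-t\ell_j-t\,(1-\ell_jz_j\ell_j^{-1})\,\frac{\pt\ell_j}{\pt z_j},$$
and its value is $c(z_j)\,\theta(t\mu(w_j))$. Hence
$$(c\theta)(\mathcal R(\psi''))-(c\theta)(\mathcal R(\psi))=\sum_jc(z_j)\,\theta(D(tw_j)),$$
which is zero by Lemma~\ref{lem.der}.

By continuity and independence of the basis, the first term is the value of $c'\cdot(\theta\circ g^{-1})$ on $\mathcal R(\psi')$. Now expand both traces as in \eqref{eq.trace}, and let $\theta$ be the indicator function of $\mathcal C$ on the finitely many trace classes involved.
\end{proof}

\section{Rigidity}

We return to the situation of Theorem~\ref{thm.rigid}. Collapsing $\pt\Sigma$ gives $(S,Z)$, where $Z$ is one point.

\subsection{Covers}

We remove the symmetries that are left over in Proposition~\ref{prop.sep} by passing to covers. Let $F_0=F$ and $F_{k+1}=F_k^p[F_k,F_k]$. Let $\Sigma_k\to\Sigma$ and $(S_k,Z_k)\to(S,Z)$ be the corresponding covers. For $k\ge1$, the set $Z_k$ has at least four points, each with ramification index $p^{k-1}$. So Proposition~\ref{prop.sep} applies on $S_k$ for large $k$.

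Let $A_k\subset\Aut(S,Z)$ consist of the maps that induce an inner automorphism of $F/F_k$. We use the standard fact that a homeomorphism of finite order of $\Sigma_k$ which is trivial on $H_1(\Sigma_k;\BZ/p^2)$ is the identity. It shows that $A_2$ is torsion free, and hence infinite cyclic.

For $k\ge2$, the quotient $A_2/A_k$ is a $p$-group, because it acts trivially on the Frattini quotient of $F/F_k$. A nontrivial element of $A_2$ is pseudo-Anosov, so it moves some conjugacy class of $F$. Free groups are conjugacy $p$-separable \cite[I.4.8]{LS}, so $\bigcap A_k=1$. Thus every subgroup of $p$-power index in $A_2$ contains some $A_k$.

\begin{lemma}\label{lem.cover}
For large $k$, every $h\in\Aut(S_k,Z_k)$ that fixes $Z_k$ pointwise is a lift of an element of $A_k$.
\end{lemma}

\begin{proof}
Let $T$ be the finite group of such maps with derivative $\pm1$. It is normalized by the deck group $F/F_k$, and it contains the commutator of $h$ with any deck transformation. It suffices to prove $T=1$, for then $h$ centralizes the deck group.

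No nontrivial deck transformation lies in $T$. Indeed, the subgroups of order $p$ in the stabilizers of the points of $Z_k$ are the lines in $H_1(\Sigma_{k-1};\BF_p)$ spanned by the boundary circles, and these lines are not all equal. So the quotient of $S_k\sm Z_k$ by $T\cdot F/F_k$ is a hyperbolic orbifold of Euler characteristic $\chi(\Sigma)/|T|$. This bounds $|T|$ independently of $k$.

Hence there is an $l$, independent of $k$, such that $F_l/F_k$ centralizes $T$. An element of $T$ then descends to a map of finite order of $\Sigma_l$. For $k\ge l+2$ this map is trivial on $H_1(\Sigma_l;\BZ/p^2)$, so it is the identity. Thus $T$ consists of deck transformations, and $T=1$.
\end{proof}

By a {\em pro-$p$ class} we mean a class under conjugation by $\wh F$.

\begin{corollary}\label{cor.class}
Let $y$ be a regular fixed point of a nontrivial element of $A_2$. The pro-$p$ class of $\ga_y$ contains no peripheral element. If it contains $\ga_{y'}$, then $y'\in A_ky$ for all $k$.
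\end{corollary}

\begin{proof}
Let $k$ be large. Since $\wh F=\wh F_kF$, we can choose representatives of the two elements that are conjugate under $\wh F_k$. They then belong to the same lift of the map to $S_k$, where they are trace equivalent. Pass to a power that fixes $Z_k$, and apply Proposition~\ref{prop.sep} and Lemma~\ref{lem.cover}.
\end{proof}

\subsection{Matching the orbits}

\begin{proof}[Proof of Theorem~\ref{thm.rigid}]
Choose $r>0$ with $f^r\in A_2$ and $f'^r\in A'_2$. Write $f^r=\varphi^d$, where $d>0$ is prime to $p$ and $\langle\varphi\rangle$ has $p$-power index in $A_2$. Similarly write $f'^r=\varphi'^{d'}$. Since $A_2$ is normal and cyclic, $\varphi$ commutes with $f$. From now on $n$ is a power of $p$. We regard mapping torus groups as subgroups of $\Aut(\wh F)$, on which $g$ acts by conjugation.

We first show that $d=d'$. The map $\varphi$ generates a pro-$p$ subgroup of $\Out(\wh F)$, so $\varphi^n$ is a limit of powers of $\varphi^{dn}$. It therefore fixes each pro-$p$ class for $\varphi^{dn}=f^{rn}$. By Corollary~\ref{cor.class}, the fixed points in the class of a regular fixed point form exactly one $\langle\varphi^n\rangle$-orbit. The other classes in $\mathcal R(f^{rn})$ are bounded in number. So $d$ is the largest absolute value of a coefficient that occurs in $\mathcal R(f^{rn})$ an unbounded number of times as $n\to\infty$. Since $g$ carries $\mathcal R(f^{rn})$ to $\mathcal R(f'^{rn})$, we get $d=d'$.

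Two elements that generate pro-$p$ subgroups and have the same $d$th power are equal. So $g\varphi g^{-1}=\varphi'$ in $\Out(\wh F')$.

Let $X_n$ and $M_n$ now refer to $\varphi$. By Corollary~\ref{cor.class}, each regular point of $X_n$ is alone in its pro-$p$ class, which has coefficient $\pm1$ in $\mathcal R(\varphi^n)$. The same holds for $\varphi'$. So $g$ matches all but boundedly many regular points of $X_n$ and $X'_n$. Adding $Z\to Z'$, we obtain bijections $\Phi_n:Y_n\to Y'_n$ with
$$\Phi_nf=f'\Phi_n\quad\text{and}\quad\Phi_n\varphi=\varphi'\Phi_n .$$

We claim that $\Phi_n$ is a linking correspondence. A cycle $\a$ is null precisely when it is the family of residues of a class $c$ on the complement of the orbits of $Z\cup\mathrm{supp}\,\a$. In that case $c$ is a linking function of $\a$. Suppose that $\Phi_n\a$ is null. After scaling, it is the family of residues of an integral class $c'$.

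Choose $k$ large, with $A_k\subset\langle\varphi^n\rangle$ and $A'_k\subset\langle\varphi'^n\rangle$. Choose a multiple $m$ of $rn$ such that the based lifts of the $m$th powers of the two monodromies are the identity on $\pt\Sigma_k$ and $\pt\Sigma'_k$. Arrange also that their pseudo-Anosov representatives fix every point above a regular point of $X_n$ or $X'_n$, with index $-1$. Their mapping tori cover $M_n^\circ$ and $M_n'^\circ$ with the same degree $e$. The restriction $g:\wh F_k\to\wh F'_k$ satisfies the assumptions made for Proposition~\ref{prop.inv}.

Let $y\in Y_n\sm Z$. The orbits of the points above $y$ are the conjugates of a power of $\ga_y$ by representatives of $F/F_k$. So $g$ matches them, up to conjugacy under $\wh F'_k$, with the orbits of the points above $\Phi_ny$. By Proposition~\ref{prop.sep} and Lemma~\ref{lem.cover}, their trace classes contain no peripheral elements, and no fixed points other than those above $y$. In particular these classes are essential. The same holds above $\Phi_ny$.

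Apply Proposition~\ref{prop.inv} to the points above $\mathrm{supp}\,\a\sm Z$ and to the pullback of $c'$. Let $c$ be the transfer of the resulting class, divided by $e$. Its residues are $\a$. Summing over the trace classes above $y$ gives
$$c(\ga_y)=c'(\ga_{\Phi_ny})\quad\text{for all } y\in Y_n\sm(Z\cup\mathrm{supp}\,\a).$$
So $\a$ is null over $\BQ_p$, and hence over $\BQ$, and it has the required linking numbers. The claim follows by symmetry.

Proposition~\ref{prop.rec} now gives a homeomorphism $h:S\to S'$. Composing with powers of $\varphi'$ preserves the equivariance of $\Phi_n$. So (a) gives $hf=f'h$ and $h\varphi=\varphi'h$. In particular $h$ does not swap the foliations, and by (b) it preserves orientation. Finally, $\Phi_n$ preserves periods, so (d) applies and $h(Z)=Z'$.
\end{proof}

\appendix

\section{Concordances between different hyperbolic fibered knots are resonant}

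Modulo a fixed prime all eigenvalues are roots of unity, so resonances cannot be excluded in advance. We therefore choose the prime after the concordance is given.

\begin{proof}[Proof of Theorem~\ref{thm.conc}]
Let $X,X'\subset W$ be the exteriors of the two knots. By duality, the eigenvalues of $t$ for $(W,X')$ are the inverses of those for $(W,X)$. Let $B$ be the set of all these eigenvalues. The homology of both pairs over $\BZ[t^{\pm1}]$ is finitely generated. So it is killed by a nonzero polynomial $q\in\BZ[t]$ whose roots lie in $B$.

Let $\Gamma$ be the group generated by $B$ and the roots of $\Delta_K\Delta_{K'}$, and let $L$ be a number field containing it. Since there is no resonance, some homomorphism $\chi:\Gamma\to\BZ$ vanishes on the roots of $\Delta_K\Delta_{K'}$ and on no element of $B$. Choose a prime $\ell$ so large that $\chi$ is nonzero modulo $\ell$ on $B$, and that $\Gamma/\Gamma^\ell$ injects into $L^*/L^{*\ell}$. It still injects after we adjoin the $\ell$th roots of unity, since that extension has degree prime to $\ell$.

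By Kummer theory and Chebotarev's theorem, there are infinitely many primes $\mathfrak p$ of the enlarged field at which the $\ell$th power residue symbol on $\Gamma$ is $\chi$ modulo $\ell$. Choose one whose characteristic $p$ does not divide the extreme coefficients of $q$, and put $m=(N\mathfrak p-1)/\ell$. Then, modulo $p$, all roots of $\Delta_K\Delta_{K'}$ are $m$th roots of unity, while $q$ is prime to $t^m-1$.

The second property shows that the inclusions $X_m\to W_m\leftarrow X'_m$ of $m$-fold cyclic covers are $\BF_p$-homology equivalences. By \cite{St} they induce isomorphisms of pro-$p$ fundamental groups. The first property shows that $f_*^m$ is unipotent on $H_1(F;\BF_p)$, so the pro-$p$ group of $X_m$ is $\wh F\rtimes\BZ_p$. The same holds for $X'_m$.

Taking the kernels of the maps to $\BZ_p$ gives an isomorphism $g:\wh F\to\wh F'$. The concordance identifies the two meridians and the two longitudes. So $gf_*=f'_*g$ and $g(\zeta)=\zeta'$. Now Theorem~\ref{thm.rigid} and \cite{GL} show that $K$ and $K'$ are isotopic.
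\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.ds}]
The exterior of the disk is the exterior $W$ of a concordance from $K$ to $K'$. We use coefficients in $\BQ[t^{\pm1}]$. The kernel of the surjection $H_1(X)\oplus H_1(X')\to H_1(W)$ is a metabolizer for the Blanchfield form, so it has half the dimension. Both summands are simple modules with nonsingular forms, so the kernel meets each of them trivially. Hence both map isomorphically onto $H_1(W)$.

So $H_i(W,X)$ and $H_i(W,X')$ vanish for $i\le1$, and by duality they vanish for all $i$. The concordance is therefore nonresonant, and Theorem~\ref{thm.conc} applies.

If the knot is a slice of an unknotted sphere, then the Mayer--Vietoris sequence shows that its Alexander module is the direct sum of those of the two hemispheres. So either hemisphere is a disk of the required kind.
\end{proof}

\end{document}
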